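\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\MC}{\operatorname{MC}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\rk}{\operatorname{rk}}
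\newcommand{\fPic}{\widehat{\operatorname{Pic}}}
\newcommand{\Art}{\mathbf{Art}}

\begin{document}
\title[Murphy's law for vector bundles on surfaces]{Murphy's law for stable vector bundles on smooth projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that moduli spaces of stable vector bundles on smooth projective surfaces satisfy Murphy's law, answering a question of Vakil. In fact, every singularity of finite type over $\Z$ occurs, up to smooth parameters, for stable bundles on any given smooth surface of degree at least six in $\PP^3$, for any polarization and in any characteristic. If the surface is allowed to vary, bundles of rank two suffice.
\par
The proof rests on the description of deformations as Maurer-Cartan elements in the endomorphisms of a free resolution. Under one vanishing condition, truncating the resolution of a graded module of finite length is a smooth operation on these elements.
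\end{abstract}

\maketitle

\section*{Introduction}

Moduli spaces of stable vector bundles on a smooth projective curve are smooth. On a complex surface they are still irreducible and generically smooth, provided that the rank and the determinant are fixed and $c_2$ is large \cite{GL,OG}. Outside this range much less is known. Mestrano and Simpson found a reducible moduli space on the very general sextic surface \cite{MS}, and Coskun, Huizenga and Kopper found moduli spaces with arbitrarily many connected components on complete intersections \cite{CHK}.

\bigskip

Following Vakil \cite{Vakil}, one says that a moduli space satisfies \emph{Murphy's law} if every singularity of finite type over $\Z$ appears on it, up to smooth morphisms. Vakil proved the law for many moduli problems, among them curves with a linear series and stable sheaves. His sheaves, however, are not locally free, and they live on projective spaces of dimension at least four. The law also holds for moduli of toric vector bundles, that is, for equivariant deformations \cite{Payne,Nodland}. Vakil asked whether it holds for the moduli of vector bundles on smooth surfaces \cite[Section 2]{Vakil}, and a positive answer is expected in \cite{CHK}.

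We give a positive answer in two forms. One can fix the surface: \emph{Murphy's law holds for $\mu$-stable bundles on every smooth surface of degree at least $6$ in $\PP^3$, with respect to every polarization}. Or one can fix the rank: \emph{Murphy's law holds for $\mu$-stable bundles of rank two on smooth projective surfaces}. Both statements are scheme-theoretic and are valid in mixed characteristic. The surface and the rank cannot be fixed at the same time, and the first statement is false in degree at most $4$.

\bigskip

The deformations of a vector bundle do not change when it is restricted to a sufficiently ample complete intersection surface. We use this for the second statement, but it is of no help for the first, since the surface depends on the bundle. Our starting point is instead the principle developed by Fiorenza, Iacono and Martinengo \cite{FIM}: the deformations of a coherent sheaf are governed by the Maurer-Cartan equation in the endomorphisms of a locally free resolution, and so two deformation problems can be compared through a morphism of differential graded algebras. We apply it to a sheaf supported at the vertex of the affine cone over a surface $S$, that is, to a graded module $N$ of finite length over the homogeneous coordinate ring $R$. If the first three terms of a free resolution of $N$ are discarded, what remains resolves a vector bundle $E$ on $S$. Discarding these terms defines a surjection of differential graded algebras. When $\omega_S=\cO_S(a)$, the second cohomology group of its kernel is dual to
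\[
\Ext^1_R(N,N)_a .
\]
If this group vanishes, then $\Def_N\to\Def_E$ is smooth.

\bigskip

There is a categorical reason to expect such a comparison. By a theorem of Orlov \cite{Orlov}, the modules concentrated in $a$ consecutive degrees embed fully faithfully in the graded singularity category of $R$. On the other hand, a module concentrated in few degrees does not see the equations of $S$, and can therefore carry geometry which has nothing to do with $S$. We will store in five consecutive degrees an arbitrary curve with a linear series. (Truncations were used in a similar way by Erman \cite{Erman} and Jelisiejew \cite{Jel} for homogeneous ideals.) Orlov's embedding would then require a surface of degree at least $9$ in $\PP^3$. We do not use it: the direct computation with Maurer-Cartan elements is elementary, works over any base and reaches degree $6$.

The bundle $E$ has no reason to be stable, so a further argument is needed to replace it by a stable bundle with the same singularity. We do this in two steps, the first of which is the syzygy construction studied by Fantechi and Mir\'o-Roig \cite{FM}.

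\bigskip

Section 1 fixes the language and recalls Vakil's theorem on linear series. In Section 2 we pass from linear series to modules of finite length, and in Section 3 from these modules to vector bundles. Section 4 contains two lemmas on subsheaves. They are used in Section 5 to prove the main result (Theorem \ref{th.main}): Murphy's law holds for $\mu$-stable bundles on every smooth complete intersection surface whose equations have degree at least $5$, with the possible exception of the quintics in $\PP^3$. Section 6 treats rank two (Theorem \ref{th.two}) and is independent of Sections 2--5. Some consequences and the limits of the two theorems are discussed in Section 7.

\bigskip

In what follows $k$ is an algebraically closed field of any characteristic, and $\Lambda$ is a complete Noetherian local ring with residue field $k$; the main examples are $k$ itself and its ring of Witt vectors. We write $\Art_\Lambda$ for the category of local Artinian $\Lambda$-algebras $(A,\m_A)$ with residue field $k$, and $X_A$ for the base change of a $\Lambda$-scheme $X$. A small extension is a surjection $B\to A$ in $\Art_\Lambda$ whose kernel $I$ satisfies $\m_BI=0$.

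\section{Singularity types and Maurer-Cartan elements}

A morphism $D\to D'$ of functors on $\Art_\Lambda$ is \emph{smooth} if the map $D(B)\to D(A)\times_{D'(A)}D'(B)$ is surjective for every small extension $B\to A$. The symbol $\Def$ always denotes a functor of isomorphism classes of flat deformations; deformations of graded modules are understood to be graded. All such functors in this paper satisfy Schlessinger's conditions and have finite dimensional tangent space, so they have hulls \cite{Sch}.

\begin{definition}
Two functors $D$ and $D'$ with hulls have the \emph{same singularity type}, written $D\approx D'$, if their hulls become isomorphic $\Lambda$-algebras after adjoining finitely many formal variables to each of them.
\end{definition}

This is the case whenever there is a smooth morphism $D\to D'$. If $Z$ is a scheme of finite type over $\Z$ and $z\in Z(k)$, we denote by $\widehat Z_z$ the functor prorepresented by the completed local ring of $Z\times\Spec\Lambda$ at $z$. If $E$ is a stable bundle, then $\Def_E$ is prorepresentable; for $\Lambda=k$ its hull is the completed local ring of the moduli space at $E$ \cite[Section 4.5]{HL}.

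Let $C$ be a smooth projective curve over $k$, let $L$ be a line bundle on $C$, and let $V\subseteq H^0(L)$ be a subspace. A deformation of $(C,L,V)$ over $A$ consists of deformations $C_A$ and $L_A$ together with a free $A$-module $V_A$ and a map $V_A\to H^0(L_A)$ lifting the inclusion. Vakil proved Murphy's law for the spaces $\mathcal G^r_d$ of such triples \cite[Theorem 1.1, M1c]{Vakil}. We use his result in the following form.

\begin{theorem}[Vakil]\label{th.vakil}
For every scheme $Z$ of finite type over $\Z$ and every $z\in Z(k)$, there is a triple $(C,L,V)$ over $k$ such that $\Def_{(C,L,V)}\approx\widehat Z_z$.
\end{theorem}

Indeed, taking fibre products turns the chain of smooth morphisms given by \cite{Vakil} into a single scheme, smooth over both $Z$ and some $\mathcal G^r_d$, with nonempty fibre over $z$. Any $k$-point of this fibre gives the required triple.

\begin{remark}\label{rm.flat}
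We will repeatedly use three standard facts about a ring $A\in\Art_\Lambda$.
\begin{enumerate}
\item If a complex $F_2\to F_1\to F_0$ of flat $A$-modules is exact modulo $\m_A$, then it is exact and $\coker(F_1\to F_0)$ is flat. The kernel of a surjection of flat modules is flat and commutes with base change.
\item If $F_A$ is a flat deformation of a coherent sheaf $F$ on a projective scheme and $H^1(F)=0$, then $H^0(F_A)$ is free and commutes with base change.
\item Let $F$ be a line bundle on a closed subscheme, regarded as a sheaf on the ambient scheme. A flat deformation of $F$ is locally cyclic by Nakayama's lemma. Hence it is a line bundle on a flat deformation of the subscheme.
\end{enumerate}
\end{remark}

Now let $R_\Lambda$ be a $\Lambda$-flat graded quotient of $\Lambda[x_0,\dots,x_n]$, and put $R_A=R_\Lambda\otimes A$ and $R=R_k$. Let $N$ be a finitely generated graded $R$-module, and let $(P,d)$ be a resolution of $N$ by finitely generated graded free modules $P_j$. We write $P_{j,A}$ for the free $R_A$-module with the same generators as $P_j$. Consider the differential graded algebra
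\[
\End^i(P)=\prod_{j}\Hom_R(P_{j+i},P_j)_0 ,
\]
with differential $[d,-]$; here the last subscript refers to the internal grading. Let $\MC_P(A)$ be the set of families $d_A$ of degree preserving maps $P_{j+1,A}\to P_{j,A}$ which lift $d$ and satisfy $d_A^2=0$. If $\Lambda=k$ and we write $d_A=d+l$, this is the Maurer-Cartan equation $[d,l]+l^2=0$ in $\End^*(P)\otimes\m_A$. The next lemma is the graded version of the affine case of \cite[Section 1]{FIM}. No exponentials are involved, so it holds over any $\Lambda$.

\begin{lemma}\label{lem.mc}
Taking $H_0$ defines a smooth, and in particular surjective, morphism $\MC_P\to\Def_N$. Two elements of $\MC_P(A)$ have the same image if and only if they are conjugate by an automorphism of $P_A$ lifting the identity.
\end{lemma}

\begin{proof}
By Remark \ref{rm.flat}(1), $(P_A,d_A)$ resolves a flat deformation $N_A$ of $N$. Given a lifting $N_B$ of $N_A$, lift the augmentation to a surjection $P_{0,B}\to N_B$. Its kernel is a flat lifting of the kernel of $P_{0,A}\to N_A$, so we can repeat the argument with $P_1$, and so on. This proves smoothness. The same induction lifts an isomorphism of deformations to a chain map which is the identity modulo $\m_A$. The converse is clear.
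\end{proof}

\section{Linear series and modules of finite length}\label{sec.series}

Fix a triple $(C,L,V)$ as above and an integer $n\ge3$, and let $T=k[x_0,\dots,x_n]$.

\begin{lemma}\label{lem.embedding}
There is an embedding $C\subset\PP^n_k$ such that $H^1(\cO_C(1))=H^1(L(1))=0$ and the multiplication map $T_2\otimes V\to H^0(L(2))$ is injective.
\end{lemma}

\begin{proof}
Choose points $q_1,\dots,q_m\in\PP^n_k$ which lie on no common quadric. Choose also disjoint finite sets $D_1,\dots,D_m\subset C$ such that, for each $i$, no nonzero element of $V$ vanishes on $D_i$. A line bundle $\cO_C(1)$ of sufficiently large degree satisfies the two vanishing conditions, and it has an $(n+1)$-tuple of sections sending each $D_i$ to $q_i$. Let $v_j$ be a basis of $V$, and let $\sum Q_j\otimes v_j$ be in the kernel of the multiplication map defined by this tuple. Then $\sum_j Q_j(q_i)v_j$ vanishes on $D_i$. So $Q_j(q_i)=0$ for all $i$ and $j$, and $Q_j=0$. Injectivity is an open condition on the tuple, and a general tuple defines an embedding because $n\ge3$.
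\end{proof}

We fix such an embedding and define a graded $T$-module $N$, a subquotient of $\bigoplus_jH^0(L(j))$, by
\begin{equation}\label{eq.N}
N_0=V,\qquad N_1=T_1\otimes V,\qquad N_j=H^0(L(j))\quad\text{for }j=2,3,4,
\end{equation}
and $N_j=0$ in all other degrees.

\begin{proposition}\label{prop.N}
We have $\Def_N\approx\Def_{(C,L,V)}$.
\end{proposition}

\begin{proof}
Let $D$ be the functor of deformations $(C_A,L_A,V_A)$ in which $C_A$ is a subscheme of $\PP^n_A$. The forgetful morphism $D\to\Def_{(C,L,V)}$ is smooth, because line bundles on curves are unobstructed and $H^1(\cO_C(1))=0$. By Remark \ref{rm.flat}(2), the formulas \eqref{eq.N} define a morphism $D\to\Def_N$. We show that it is smooth too.

Let $B\to A$ be a small extension, let $N_A$ be the module associated with an element $(C_A,L_A,V_A)$ of $D(A)$, and let $N_B$ be a lifting of $N_A$. The sheaf $L$ is $2$-regular, so the module $M=\bigoplus_{j\ge2}H^0(L(j))$ has a linear resolution $P$ over $T$ \cite{EG}. Thus $P_0$, $P_1$ and $P_2$ are generated in degrees $2$, $3$ and $4$. By Lemma \ref{lem.mc}, we can lift $P$ to a resolution $P_A$ of $M_A=\bigoplus_{j\ge2}H^0(L_A(j))$.

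Lift the augmentation to a surjection $P_{0,B}\to (N_B)_{\ge2}$. In degrees at most $4$ its kernel is a flat lifting of the kernel of $P_{0,A}\to M_A$. Hence the first differential lifts to a map $P_{1,B}\to P_{0,B}$ whose image equals this kernel in degrees at most $4$. For the same reason the second differential lifts, and we obtain a complex
\[
P_{2,B}\to P_{1,B}\to P_{0,B}.
\]
By Remark \ref{rm.flat}(1), the cokernel $M_B$ of the last map is a flat lifting of $M_A$. By construction $M_B/(M_B)_{\ge5}=(N_B)_{\ge2}$. The sheaf $L_B$ associated with $M_B$ is a flat lifting of $L_A$, and so it is a line bundle on a flat lifting $C_B\subset\PP^n_B$ of $C_A$. For $j\ge2$ the natural map $(M_B)_j\to H^0(L_B(j))$ is a map of free modules which is bijective modulo $\m_B$, hence bijective.

Put $V_B=(N_B)_0$. The ideal $B[x]_{\ge2}$ of $B[x]=B[x_0,\dots,x_n]$ has generators in degree $2$ and relations in degree $3$. Therefore multiplication by an element $v\in V_B$ extends uniquely to a homomorphism $B[x]_{\ge2}\to M_B$, which gives a section of $L_B$. The resulting map $V_B\to H^0(L_B)$ lifts the given map over $A$. Finally, $B[x]_1\otimes V_B\to(N_B)_1$ is bijective, since it is so modulo $\m_B$. Thus $N_B$ is the module associated with $(C_B,L_B,V_B)$.
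\end{proof}

The reason for taking $N_1=T_1\otimes V$, rather than $H^0(L(1))$, is the following vanishing.

\begin{lemma}\label{lem.vanishing}
Let $R_\Lambda$ be a quotient of $\Lambda[x_0,\dots,x_n]$ by forms of degree at least $5$. Then $N$ is an $R$-module, its deformations as an $R$-module and as a $T$-module are the same, and $\Ext^1_R(N,N)_a=0$ for every $a\ge2$.
\end{lemma}

\begin{proof}
A module concentrated in degrees $0,\dots,4$ is annihilated by every form of degree at least $5$; this gives the first two claims. Let $P$ be the minimal free resolution of $N$ over $R$. By Lemma \ref{lem.embedding} and \eqref{eq.N}, the map $P_0\to N$ is bijective in degrees at most $2$. So $P_1$ is generated in degrees at least $3$. Since $N_j=0$ for $j\ge5$, we get $\Hom_R(P_1,N)_a=0$ for $a\ge2$.
\end{proof}

\section{Truncated resolutions}\label{sec.trunc}

From here to the end of Section \ref{sec.main}, $S\subset\PP^n_\Lambda$ is defined by forms of degrees $d_1,\dots,d_{n-2}$, and its closed fibre $S_k$ is a smooth surface. Let $R_\Lambda$ be the quotient of the polynomial ring by these forms, and put
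\[
a=d_1+\dots+d_{n-2}-n-1 .
\]
Then $R_\Lambda$ is flat over $\Lambda$, and $R$ is a Gorenstein ring of dimension $3$ with canonical module $R(a)$. We write $\cO$ for $\cO_{S_k}$. The canonical bundle of $S_k$ is $\cO(a)$, and $H^1(\cO(j))=0$ for all $j$.

Let $N$ be a graded $R$-module of finite length with a free resolution $P$. The quotient complex $P_{\ge3}=P/P_{\le2}$ is a resolution of the third syzygy module $\Omega=\coker(P_4\to P_3)$. Forgetting the first three differentials defines a morphism $\MC_P\to\MC_{P_{\ge3}}$. By Lemma \ref{lem.mc} it descends to a morphism $\Def_N\to\Def_\Omega$.

\begin{proposition}\label{prop.trunc}
If $\Ext^1_R(N,N)_a=0$, then $\Def_N\to\Def_\Omega$ is smooth.
\end{proposition}

\begin{proof}
Endomorphisms of nonnegative degree preserve $P_{\le2}$. So there is a surjection of differential graded algebras $\End^{\ge0}(P)\to\End^{\ge0}(P_{\ge3})$, with kernel
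\[
J^i=\bigoplus_{j=0}^2\Hom_R(P_{j+i},P_j)_0,\qquad i\ge0 .
\]
We first compute $H^2(J)$. In nonnegative degrees $J$ coincides with the complex $(P^\vee\otimes_RP_{\le2})_0$, where $P^\vee=\Hom_R(P,R)$. By graded local duality, the only cohomology of $P^\vee$ is
\[
\Ext^3_R(N,R)=N^*(-a),\qquad\text{where } N^*=\Hom_k(N,k).
\]
As $P_{\le2}$ is a bounded complex of free modules, we obtain
\[
H^2(J)=H_1(N^*\otimes_RP_{\le2})_{-a}=H_1(N^*\otimes_RP)_{-a}.
\]
The complex $(N^*\otimes_RP)_{-a}$ is the $k$-dual of $\Hom_R(P,N)_a$. Hence $H^2(J)$ is dual to $\Ext^1_R(N,N)_a$, and it vanishes.

Now let $B\to A$ be a small extension with kernel $I$. Take $d_A\in\MC_P(A)$ and a lifting of its truncation to $\MC_{P_{\ge3}}(B)$. Lift the three remaining differentials arbitrarily, and call $d_B$ the resulting family of maps. Then $d_B^2$ lies in $J^2\otimes_kI$, and it is a cocycle because $d_B$ commutes with $d_B^2$. So $d_B^2=[d,h]$ for some $h\in J^1\otimes_kI$, and
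\[
(d_B-h)^2=d_B^2-[d,h]=0 .
\]
The element $d_B-h$ lifts $d_A$ and has the prescribed truncation. Thus $\MC_P\to\MC_{P_{\ge3}}$ is smooth. By Lemma \ref{lem.mc}, the composite $\MC_P\to\Def_N\to\Def_\Omega$ is smooth and its first arrow is surjective. It follows that the second arrow is smooth.
\end{proof}

\begin{remark}
For modules over local rings, the maps of deformation functors induced by Cohen-Macaulay approximation were studied by Ile \cite{Ile}. The grading is essential for us: only one graded piece of $\Ext^1_R(N,N)$ has to vanish, and it is not the one which contains the deformations of $N$.
\end{remark}

\begin{corollary}\label{cor.acm}
If $\Ext^1_R(N,N)_a=0$, then the sheaf $E$ associated with $\Omega$ is a vector bundle on $S_k$ with $\Def_E\approx\Def_N$.
\end{corollary}

\begin{proof}
Being a third syzygy, $\Omega$ is a maximal Cohen-Macaulay module. Therefore $E$ is locally free, $\Omega=\bigoplus_jH^0(E(j))$, and $H^1(E(j))=0$ for all $j$. By Remark \ref{rm.flat}(2), the rule $E_A\mapsto\bigoplus_jH^0(E_A(j))$ defines a morphism $\Def_E\to\Def_\Omega$. It is inverse to sheafification, because the natural comparison maps are maps of flat objects which are isomorphisms modulo $\m_A$. So $\Def_E\cong\Def_\Omega$, and Proposition \ref{prop.trunc} applies.
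\end{proof}

\section{Two lemmas on subsheaves}

Consider an exact sequence of coherent sheaves on $S_k$,
\[
0\to G\xrightarrow{\ \iota\ }F\to Q\to0,
\]
with $G$ and $F$ locally free. Let $\Def_\iota$ be the functor of deformations $\iota_A\colon G_A\to F_A$ of $\iota$, in which both bundles vary. By Remark \ref{rm.flat}(1), $\iota_A$ is injective and its cokernel $Q_A$ is flat. So $\Def_\iota$ is also the functor of deformations of the surjection $F\to Q$.

\begin{lemma}\label{lem.kernel}
Suppose that $F=(U\otimes\cO)\oplus F'$, where $U$ is a vector space and $H^1(F')=H^1(F'^\vee)=0$.
\begin{enumerate}
\item Adding the trivial summand defines a smooth morphism $\Def_{F'}\to\Def_F$.
\item If the multiplication map
\begin{equation}\label{eq.mult}
U\otimes H^0(F^\vee(a))\to H^0(Q\otimes F^\vee(a))
\end{equation}
is surjective, then $\Def_\iota\to\Def_G$ is smooth.
\end{enumerate}
\end{lemma}

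\begin{proof}
Let $B\to A$ be a small extension with kernel $I$.

(1) Let $F_B$ be a lifting of $(U\otimes\cO_{S_A})\oplus F'_A$. Since $H^1(F)=H^1(F^\vee)=0$, the inclusion of the trivial summand and the projection onto it both lift to $B$. Their composite is an automorphism, so $F_B$ splits, and the kernel of the projection lifts $F'_A$.

(2) Consider the exact sequence
\begin{multline*}
\Ext^1(F,F)\xrightarrow{\iota^*}\Ext^1(G,F)\to\Ext^2(Q,F)\\
\xrightarrow{\ \gamma\ }\Ext^2(F,F)\xrightarrow{\iota^*}\Ext^2(G,F),
\end{multline*}
and the restriction map $\rho\colon\Ext^2(F,F)\to\Ext^2(U\otimes\cO,F)$. The composite $\rho\gamma$ is Serre dual to \eqref{eq.mult}, hence injective. In particular the first arrow of the sequence is surjective.

Take $\iota_A\colon G_A\to F_A$ and a lifting $G_B$ of $G_A$. Let $o\in\Ext^2(F,F)\otimes I$ be the obstruction to lifting $F_A$. Obstruction classes commute with the morphism $\iota_A$, and $G_A$ lifts; so $\iota^*o=0$, and $o$ is in the image of $\gamma$. By (1), the decomposition of $F$ extends to $F_A$, with trivial first summand; so $\rho(o)=0$. It follows that $o=0$.

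Choose a lifting $F_B$. The obstruction to extending $\iota_A$ to a map $G_B\to F_B$ lies in $\Ext^1(G,F)\otimes I$. Changing $F_B$ by a class $\eta\in\Ext^1(F,F)\otimes I$ changes this obstruction by $\pm\iota^*\eta$. Hence it vanishes for a suitable $F_B$.
\end{proof}

For $F'=0$ and $Q$ locally free, $G$ is a generalized syzygy bundle in the sense of \cite{FM}. In that case the dual form of the hypothesis in (2) is pointed out in the introduction of that paper, which deals with simple bundles.

\begin{corollary}\label{cor.syzygy}
Assume $a\ge0$. For every vector bundle $E$ on $S_k$ there is a vector bundle $F'$ such that $\Def_{F'}\approx\Def_E$, the bundles $F'$ and $F'^\vee(1)$ are globally generated, and $H^1(F')=H^1(F'^\vee)=0$.
\end{corollary}

\begin{proof}
After a twist we may assume that $E$ is $0$-regular. Put $U=H^0(E)$, and let $\iota\colon G\to U\otimes\cO$ be the kernel of the evaluation map. The maps $U\otimes H^0(\cO(j))\to H^0(E(j))$ are surjective for $j\ge0$. So $\Def_\iota\to\Def_G$ is smooth by Lemma \ref{lem.kernel}. The morphism $\Def_\iota\to\Def_E$ is smooth as well, since every deformation of $U\otimes\cO$ is trivial and $H^1(E)=0$.

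Take $F'=G^\vee$, which is a quotient of a trivial bundle. We have $H^1(G(j))=0$ for $j\ge0$, and so $H^1(F'^\vee)=0$ and $H^1(F')=H^1(G(a))^*=0$. Finally, $G$ is a quotient of the kernel of $U\otimes\cO_{\PP^n}\to E$. This kernel is $1$-regular, so $G(1)$ is globally generated.
\end{proof}

Fix now an ample divisor $H$ on $S_k$. For a coherent sheaf $F$ we write $\deg F=c_1(F)\cdot H$, and $\mu(F)=\deg F/\rk F$ if the rank is positive. A torsion free sheaf is \emph{$\mu_H$-stable} if all its nonzero subsheaves of smaller rank have smaller slope. The second lemma is a crude bound of the kind given by Green's vanishing theorem \cite{Green}; we include a direct proof.

\begin{lemma}\label{lem.bound}
For every integer $\delta$ there is a constant $c(\delta)$ with the following property. If $K$ is a saturated subsheaf of a trivial bundle $U\otimes\cO$, with $H^0(K)=0$ and $\deg K\ge-\delta$, then $\rk K\le c(\delta)$.
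\end{lemma}

\begin{proof}
Let $Q=(U\otimes\cO)/K$, a torsion free sheaf of rank $q$. Choose $q$ elements of $U$ which give an injection $\cO^q\to Q$, and let $D$ be the divisor of its determinant. Then $D\cdot H=-\deg K\le\delta$. The adjugate matrix, defined where $Q$ is locally free and extended over the remaining points, gives inclusions $\cO^q\subseteq Q\subseteq\cO(D)^q$. So $Q'=Q/\cO^q$ is a subsheaf of $\cO_D(D)^q$ of degree $D\cdot H$.

Every nonzero subsheaf of $\cO_D(D)^q$ has positive degree. Passing to the kernel of a nonzero coordinate projection therefore lowers the degree, and at most $\delta$ projections suffice to embed $Q'$. Since $H^0(K)=0$, the space $U/k^q$ injects into $H^0(Q')$. Hence
\[
\rk K=\dim U-q\le h^0(Q')\le\delta\, h^0(\cO_D(D)).
\]
The effective divisors of degree at most $\delta$ form a bounded family, so the right hand side is bounded in terms of $\delta$.
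\end{proof}

\section{Proof of the main theorem}\label{sec.main}

It remains to show that stability imposes no restriction on singularities. To this end we add a large trivial summand to the bundle of Corollary \ref{cor.syzygy}, and perform an elementary modification along a fixed curve.

\begin{proposition}\label{prop.stable}
Assume $a\ge2$. For every vector bundle $E$ on $S_k$ there is a $\mu_H$-stable vector bundle $G$ on $S_k$ such that $\Def_G\approx\Def_E$.
\end{proposition}

\begin{proof}
Let $F'$ be as in Corollary \ref{cor.syzygy}, and put $e=\deg F'\ge0$. Fix a smooth connected curve $\Gamma\in|\cO(m)|$ such that $\delta=\Gamma\cdot H>e$, and let $Q=\cO_\Gamma(t)$. The integer $t$ will be large with respect to $F'$ and $\Gamma$.

\smallskip
\emph{Step 1. There is a map $\psi\colon F'\to Q$ which vanishes on no nonzero saturated subsheaf of $F'$ of nonnegative degree.}

By Grothendieck's lemma \cite[Lemma 1.7.9]{HL}, the torsion free quotients of $F'$ of degree at most $e$ form a bounded family. So the subsheaves in question are parametrized by a scheme $\Sigma$ of finite type. For a point $p\in\Gamma$ and a linear form $\lambda$ on the fibre of $F'$ at $p$, the subsheaves which are not annihilated by $\lambda$ form an open subset of $\Sigma$. A saturated subsheaf is a subbundle away from finitely many points, so it lies in such an open subset for all but finitely many $p$. By Noetherian induction, $\Sigma$ is covered by the open sets of finitely many pairs $(p_i,\lambda_i)$ with distinct $p_i$. For large $t$ there is a map $\psi$ which induces $\lambda_i$ at each $p_i$, in some trivialization of $Q$ at these points.

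\smallskip
\emph{Step 2. There is a subspace $U\subseteq H^0(Q)$ of dimension at least $h^0(Q)/2$ such that $U\cap\psi(H^0(F'))=0$ and $U\otimes H^0(\cO(1))\to H^0(Q(1))$ is surjective.}

Two linear forms $x,y$ without common zeros on $\Gamma$ define a finite map $\pi\colon\Gamma\to\PP^1$. We have $\pi_*Q=\bigoplus_i\cO_{\PP^1}(t_i)$, where the $t_i$ tend to infinity with $t$. In the $i$-th summand take the monomials $x^jy^{t_i-j}$ with $j$ even or $j=t_i$. The span of all these monomials has the surjectivity property and dimension at least $h^0(Q)/2$. For large $t$ its codimension is at least $h^0(F')$. A general subspace of the same dimension therefore has all the required properties.

\smallskip
In particular $U$ generates $Q$. We put $F=(U\otimes\cO)\oplus F'$ and define $G$ by the exact sequence
\[
0\to G\xrightarrow{\ \iota\ }F\xrightarrow{(\mathrm{ev},\psi)}Q\to0 .
\]
Then $G$ is locally free of degree $e-\delta<0$, and its rank $r$ tends to infinity with $t$.

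\smallskip
\emph{Step 3. We have $\Def_G\approx\Def_E$.}

The bundle $F^\vee(a-1)$ is a sum of copies of $\cO(a-1)$ and $F'^\vee(a-1)$. These two bundles are globally generated and independent of $t$. By Serre vanishing, for large $t$ the map
\[
H^0(Q(1))\otimes H^0(F^\vee(a-1))\to H^0(Q\otimes F^\vee(a))
\]
is surjective, and $H^1(Q\otimes F^\vee)=0$. Together with Step 2, this shows that \eqref{eq.mult} is surjective. So $\Def_\iota\to\Def_G$ is smooth by Lemma \ref{lem.kernel}(2).

Next we check that $\Def_\iota\to\Def_F$ is smooth. Take a deformation $F_A\to Q_A$ and a lifting $F_B$ of $F_A$. The sheaf $Q_A$ is a line bundle on a relative Cartier divisor $\Gamma_A\subset S_A$. Since $H^1(\cO)=0$, this divisor is cut out by a section of $\cO_{S_A}(m)$. The section lifts to $B$, since $H^1(\cO(m))=0$, and defines a lifting $\Gamma_B$. The line bundle $Q_A$ extends to $\Gamma_B$ because $\Gamma$ is a curve. The surjection then extends because $H^1(Q\otimes F^\vee)=0$. Using also Lemma \ref{lem.kernel}(1), we get
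\[
\Def_G\approx\Def_\iota\approx\Def_F\approx\Def_{F'}\approx\Def_E .
\]

\smallskip
\emph{Step 4. The bundle $G$ is $\mu_H$-stable for large $t$.}

Suppose that it is not. Among the nonzero saturated subsheaves of $G$ of rank less than $r$, consider those of maximal slope, and let $G'$ be one of minimal rank. Then $G'$ is $\mu_H$-stable and $\mu(G')\ge\mu(G)$. As $\deg G<0$, this gives
\begin{equation}\label{eq.deg}
\deg G'>e-\delta .
\end{equation}
The bundle $F$ is globally generated, so all its subsheaves have degree at most $e$. Let $G''$ be the saturation of $G'$ in $F$. The quotient $G''/G'$ embeds in $Q$. If it were nonzero it would have degree $\delta$, against \eqref{eq.deg}. Thus $G'$ is saturated in $F$, and in particular reflexive.

Assume first that $\deg G'\ge0$. By Step 1, $G'$ is not contained in $F'$, so it has a nonzero map to $\cO$. By stability $G'$ has rank one, and so $G'\cong\cO$. It is then generated by a section $(u,s)\in U\oplus H^0(F')$ with $u\ne0$ and $u+\psi(s)=0$. This contradicts Step 2.

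Hence $\deg G'\le-1$. From $\mu(G')\ge\mu(G)\ge-\delta/r$ we get $\rk G'\ge r/\delta$. The sheaf $K=G'\cap(U\otimes\cO)$ is saturated in $U\otimes\cO$, and it has no sections because $U$ injects into $H^0(Q)$. The quotient $G'/K$ embeds in $F'$, so $\deg K\ge\deg G'-e>-\delta$. Lemma \ref{lem.bound} now gives
\[
r/\delta\le\rk G'\le\rk K+\rk F'\le c(\delta)+\rk F',
\]
which is false for large $t$.
\end{proof}

We can now put the three constructions together.

\begin{theorem}\label{th.main}
Let $S\subset\PP^n_\Lambda$ be a smooth complete intersection surface of multidegree $(d_1,\dots,d_{n-2})$. Assume that either $n=3$ and $d_1\ge6$, or $n\ge4$ and all $d_i\ge5$. Let $H$ be an ample divisor on $S_k$. Then, for every scheme $Z$ of finite type over $\Z$ and every $z\in Z(k)$, there is a $\mu_H$-stable vector bundle $G$ on $S_k$ such that
\[
\Def_G\approx\widehat Z_z .
\]
\end{theorem}

\begin{proof}
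In both cases all $d_i\ge5$ and $a\ge2$. Let $(C,L,V)$ be given by Theorem \ref{th.vakil}, and let $N$ be the module \eqref{eq.N}. By Proposition \ref{prop.N} and Lemma \ref{lem.vanishing}, $N$ is an $R$-module of finite length with $\Def_N\approx\widehat Z_z$ and $\Ext^1_R(N,N)_a=0$. Corollary \ref{cor.acm} gives a vector bundle with the same singularity type, and Proposition \ref{prop.stable} replaces it by a stable one.
\end{proof}

\section{Bundles of rank two}

In this section $Z$ is any scheme of finite type over $\Lambda$, and $z$ is a $k$-point of its closed fibre. We first realize $\widehat\cO_{Z,z}$ as the locus, inside a Picard scheme, along which a section of a line bundle survives. Then we turn this section into an extension class.

For a smooth projective $\Lambda$-scheme $X$ with connected fibres, let $\fPic_X$ be the functor of deformations of the trivial line bundle. It is prorepresentable, with tangent space $H^1(\cO_{X_k})$. Recall that a morphism of prorepresentable functors is an isomorphism if its source is smooth over $\Lambda$ and it is bijective on tangent spaces.

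\begin{lemma}\label{lem.jump}
There are a smooth projective $\Lambda$-scheme $Y$ with connected fibres, a line bundle $\cM$ on $Y$, and an identification of $\fPic_Y$ with the formal spectrum of $\Lambda[[t_1,\dots,t_g]]$, such that:
\begin{enumerate}
\item $H^i(Y_k,\cM^{-1})=0$ for all $i$;
\item there is a presentation $\widehat\cO_{Z,z}=\Lambda[[t_1,\dots,t_g]]/(\varphi_1,\dots,\varphi_c)$ such that, for $\alpha\in\fPic_Y(A)$ and compatibly with base change,
\[
H^0(Y_A,\cM\otimes\alpha)\cong\{\lambda\in A\mid\lambda\varphi_j(\alpha)=0\text{ for all }j\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Start from any presentation of $\widehat\cO_{Z,z}$ by a nonempty list of polynomials. By introducing copies $t'$ of the variables $t$, with equations $t'-t$, we may assume that the polynomials have degree at most one in each variable. Next replace each equation $\varphi$ by the three equations $\varphi+uv$, $u$, $v$, using two new variables each time. Now $g\ge2$, and the $\varphi_j$ are also linearly independent modulo $\m_\Lambda$.

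Let $C$ be an elliptic curve over $\Lambda$ with three disjoint sections $o,p,q$. Trivialize $\cO_C(o)$ and $\cO_C(p)$ along $o$ and along $q$, and let
\[
\cW=\ker\bigl(\cO_C(o)\oplus\cO_C(p)\to\cO_q\bigr),
\]
where the map is the difference of the two evaluations. This is a bundle of rank two and degree one. Take $\alpha\in\fPic_C(A)$ and trivialize it along $o$ and $q$. The bundles $\alpha(o)$ and $\alpha(p)$ have unique sections $s'$ and $s''$ with value $1$ at $q$. So $H^0(\cW\otimes\alpha)$ is free with generator $(s',s'')$, and $H^1(\cW\otimes\alpha)=0$. The ratio
\[
t(\alpha)=s'(o)/s''(o)\in\m_A
\]
does not depend on the trivializations of $\alpha$. It vanishes only if the divisor of $s'$ is $o$, that is, only if $\alpha$ is trivial. Hence $t$ is a formal coordinate on $\fPic_C$, and we get coordinates $t_1,\dots,t_g$ on $\fPic_{C^g}=(\fPic_C)^g$.

By the K\"unneth formula, $H^0(\cW^{\boxtimes g}\otimes\alpha)$ is free of rank one for $\alpha\in\fPic_{C^g}(A)$. Up to a unit, the value of a generator at $(o,\dots,o)$ is the vector of all squarefree monomials in the $t_i(\alpha)$. Thus the $\varphi_j$ can be read as linear forms on the fibre of $\cW^{\boxtimes g}$ along this section, and they define a surjection onto $\Lambda^c$. Let $b$ be the blow-up of $C^g$ along the section, with exceptional divisor $\Delta$, and put
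\[
\cV=\ker\bigl(b^*\cW^{\boxtimes g}\xrightarrow{(\varphi_j)}\cO_\Delta^{\,c}\bigr).
\]
This is a vector bundle of rank $2^g$. Let $Y=\PP(\cV)$ be the bundle of its rank one quotients, and let $\cM=\cO_Y(1)$. Pull-back identifies $\fPic_{C^g}$ with $\fPic_Y$. Property (1) holds because $\cM^{-1}$ has no cohomology on the fibres of the projective bundle. Property (2) follows from $H^0(\cM\otimes\alpha)=H^0(\cV\otimes\alpha)$ and the definition of $\cV$.
\end{proof}

Stability will be obtained by the familiar device of moving the polarization slightly off a wall; see for instance \cite{Qin}.

\begin{theorem}\label{th.two}
Let $Z$ be a scheme of finite type over $\Lambda$, and let $z$ be a $k$-point of its closed fibre. There are a smooth projective surface $S$ over $\Lambda$, an ample divisor $H$ on $S_k$, and a $\mu_H$-stable vector bundle $E$ of rank two on $S_k$, such that $\Def_E$ is prorepresented by a power series ring over $\widehat\cO_{Z,z}$. If $\operatorname{char}k\ne2$, then the deformations of $E$ whose determinant is a suitable fixed line bundle on $S$ are prorepresented by $\widehat\cO_{Z,z}$ itself.
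\end{theorem}

\begin{proof}
Take $Y$ and $\cM$ from Lemma \ref{lem.jump}, and let $\widehat Z\subseteq\fPic_Y$ be the subfunctor defined by the $\varphi_j$. The space $H^0(Y_k,\cM)$ is spanned by one section $s$. This section lifts to $\cM\otimes\alpha$ if and only if $\alpha\in\widehat Z(A)$, and the lifting is then unique up to $1+\m_A$.

Put $X=\PP^1\times Y$ and $\cL=\cO(-2)\boxtimes\cM$. Then $\fPic_X=\fPic_Y$ and $H^1(X_A,\cL\otimes\alpha)=H^0(Y_A,\cM\otimes\alpha)$. So $s$ defines a nonsplit extension on $X_k$,
\[
0\to\cL\to\cE\to\cO_{X_k}\to0 .
\]
By Lemma \ref{lem.jump}(1) we have $H^0(X_k,\cL^{-1})=H^1(X_k,\cL^{-1})=0$. Hence the subbundle $\cL$ extends uniquely to a subbundle of any deformation $\cE_A$. In other words, $\cE_A$ is in a unique way an extension
\[
0\to\cL\otimes\alpha\otimes\beta\to\cE_A\to\beta\to0,\qquad\alpha,\beta\in\fPic_X(A),
\]
whose class lifts $s$. This proves that $\Def_\cE\cong\widehat Z\times\fPic_X$.

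Let $\nu=\dim Y_k$, let $H_Y$ be an ample class on $Y$, and let $h$ be the class of a fibre of $X\to\PP^1$. Since $\cM$ is effective and nontrivial on $Y_k$, we have $\cM\cdot H_Y^{\nu-1}>0$. For $H_0=uh+vH_Y$ we compute
\[
\cL\cdot H_0^{\nu}=v^{\nu-1}\bigl(\nu u\,\cM\cdot H_Y^{\nu-1}-2v\,H_Y^{\nu}\bigr),\qquad
\cL\cdot h\cdot H_0^{\nu-1}=v^{\nu-1}\cM\cdot H_Y^{\nu-1}.
\]
Choose positive integers $u,v$ for which the first number is zero; the second is positive.

Cut $X_k$ successively by $\nu-1$ general members of sufficiently high multiples of $H_0$, and lift their equations to $\Lambda$. This gives a smooth projective surface $S\subset X$. At each step we cut a smooth variety of dimension at least three. So, by Serre duality and Serre vanishing, we can arrange that restriction from $X_k$ to $S_k$ is bijective on $H^1$ and injective on $H^2$ for the three bundles $\cO_{X_k}$, $\cL$ and $\cE^\vee\otimes\cE$. Let $E=\cE|_{S_k}$. Then $\fPic_S=\fPic_X$, and the extension defining $E$ does not split. Moreover $\Def_\cE\to\Def_E$ is bijective on tangent spaces and injective on obstruction spaces, so the two functors have the same hull.

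On $S_k$ we have $\cL\cdot H_0=0$ and $w=\cL\cdot h>0$. For large $m$ the class $H=mH_0-h$ is ample, and $D\cdot H>w$ for every curve $D\subset S_k$. With respect to $H$ we have $\deg\cL=-w$ and $\mu(E)=-w/2$. A line bundle mapping nontrivially to $E$ either maps to $\cL$, or is of the form $\cO_{S_k}(-D)$ with $D$ effective. In the second case $D\neq0$, because the extension does not split. In both cases its degree is at most $-w$. Thus $E$ is $\mu_H$-stable, and
\[
\Def_E\cong\widehat Z\times\fPic_S .
\]
This proves the first claim. The deformation corresponding to $(\alpha,\beta)$ has determinant $\cL\otimes\alpha\otimes\beta^{2}$. If $\operatorname{char}k\ne2$, squaring is an automorphism of $\fPic_S$. So for each $\alpha$ there is exactly one $\beta$ for which the determinant is $\cL$, and the second claim follows.
\end{proof}

\section{Conclusions and a remaining case}

We stated our results in terms of hulls, but they imply Murphy's law in its original form. Fix $d\ge6$, let $\mathcal H$ be the smooth $\Z$-scheme of smooth surfaces of degree $d$ in $\PP^3$, and let $\mathfrak M\to\mathcal H$ be the stack of bundles on these surfaces which are $\mu$-stable for the hyperplane class. Let $W$ be $k$ in characteristic zero, and the ring of Witt vectors of $k$ otherwise. Apply Theorem \ref{th.main} with $\Lambda$ the completed local ring of $\mathcal H_W$ at a $k$-point, which is a power series ring over $W$. We find that $Z_W$ and a smooth chart of $\mathfrak M_W$, each multiplied by an affine space, have isomorphic completed local rings. By Artin approximation \cite{Artin} they have a common \'etale neighbourhood. By Popescu's theorem \cite{Popescu}, $W$ is a filtered colimit of smooth $\Z$-algebras, so this neighbourhood descends to a scheme which is smooth over both $Z$ and $\mathfrak M$. Thus $\mathfrak M$ satisfies Murphy's law in the sense of \cite{Vakil}.

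For example, on any one smooth complex sextic there are stable bundles at which the moduli space has any given number of branches, and there are components with any given generic nonreduced structure defined over $\mathbb Q$. If $\operatorname{char}k=p$ and $S$ is a smooth sextic over $W$, then taking $Z=\Spec\Z/p^m$ gives a stable bundle on $S_k$ which lifts to $S$ modulo $p^m$ but not modulo $p^{m+1}$. Stopping the proof at Corollary \ref{cor.acm} shows that Murphy's law also holds for arithmetically Cohen-Macaulay bundles, not necessarily stable, on each of the surfaces of Theorem \ref{th.main}.

\bigskip

The two theorems cannot be combined. On a fixed polarized complex surface, the dimension of $\Ext^2(E,E)$ is bounded for stable bundles $E$ of fixed rank \cite[Section 4.5]{HL}. This bounds the minimal number of equations of the hull of $\Def_E$, which is an invariant of the singularity type. So the rank has to be unbounded in Theorem \ref{th.main}, and the polarized surface has to vary in Theorem \ref{th.two}.

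Some bound on the degree is also necessary in Theorem \ref{th.main}. On a smooth surface of degree at most $3$ in $\PP^3_k$, every stable bundle has $\Ext^2(E,E)=0$. On a smooth quartic the moduli spaces of stable bundles are smooth by Mukai's theorem \cite{Mukai}. Among smooth surfaces in $\PP^3$ this leaves only the quintics, and we do not know whether Murphy's law holds on them. There $a=1$, and Lemma \ref{lem.vanishing} no longer gives the vanishing required by Proposition \ref{prop.trunc}.

\end{document}
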